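\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathrm{Diff}_{\partial}}
\def\M{\mathcal{M}}
\def\e{\mathbf{e}}
\def\ep{\varepsilon}

\title{On stable stems and the high homotopy groups of $\D(D^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq 5$ be odd. We prove that $\pi_k\D(D^d)$ contains nonzero torsion for every sufficiently large $k$. We also prove that, for each prime $p\geq 5$, every $p$-primary stable homotopy group of spheres is a direct summand of infinitely many of these groups. The same holds for the concordance groups of discs of even dimension at least $4$. The proofs use stable cohomotopy classes of disc bundles, which we define by counting planar graphs of flow lines.
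\end{abstract}

\maketitle

\section{Introduction}

\subsection{Torsion in $\pi_k\D(D^d)$ and the Gromoll filtration}
Write $\D(D^d)$ for the group of diffeomorphisms of the $d$-disc which fix a neighbourhood of the boundary. The classical way to detect torsion in its homotopy groups is the Gromoll homomorphism
\[
\pi_k\D(D^d)\longrightarrow \Theta_{k+d+1}
\]
to the group of homotopy spheres. Its image is the Gromoll filtration group $\Gamma^{k+d+1}_{k+1}$.

Antonelli, Burghelea and Kahn \cite{ABK} found elements of this image by plumbing, and Burghelea and Lashof \cite{BL} propagated such elements by composing with homotopy classes of spheres. Wang \cite{Wang} combined the two methods with Toda brackets. He computed several Gromoll filtration groups and obtained torsion summands in low degrees, for instance in $\pi_3$, $\pi_6$ and $\pi_8$ of $\D(D^6)$. Crowley, Schick and Steimle \cite{CS,CSS} obtained periodic families: for $d\geq 6$ there are elements of order two in all large degrees with $k+d+1\equiv 1,2\pmod 8$.

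To reach every large $k$ in this way, one would need exotic spheres in every large dimension, lying almost at the bottom of the Gromoll filtration.

\subsection{Rational classes}
The rational homotopy groups are known in ranges of degrees depending on $d$, by work of Farrell and Hsiang \cite{FH}, Kupers and Randal-Williams \cite{KuRW}, and Krannich and Randal-Williams \cite{KrRW}. There are also infinite families. Extending a theorem of Weiss \cite{Weiss}, Krannich and Kupers \cite{KK} showed for $d\geq 6$ that topological Pontryagin classes detect elements in all large degrees with $k+d+1\equiv 3\pmod 4$. For odd $d\geq 5$, Watanabe \cite{Wat} used surgery along trivalent graphs to construct elements of infinite order in the degrees $k=m(d-3)-1$, $m\geq 2$. He detected them by Kontsevich's configuration space integrals \cite{Kon}. Botvinnik and Watanabe \cite{BW1,BW2} have extended this construction to concordances and to graphs of higher valence.

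For each $d$, the families listed so far miss infinitely many degrees. To our knowledge, it was not known for any $d\geq 5$ whether infinitely many of the groups $\pi_k\D(D^d)$ vanish.

\subsection{Main results}

\subsubsection{Nonvanishing}
We settle this question in odd dimensions.

\begin{bigthm}\label{thmA}
Let $d\geq 5$ be odd. Then $\pi_k\D(D^d)\neq 0$ for all sufficiently large $k$. More precisely, there is a constant $c_d>0$ such that, for all sufficiently large $k$, this group has $p$-torsion for at least $c_d\sqrt{k}/\log k$ primes $p$.
\end{bigthm}

\subsubsection{Stable stems}
Theorem \ref{thmA} follows from a stable splitting. Write $QX=\Omega^\infty\Sigma^\infty X$, and write $\pi^s_j$ for the $j$-th stable stem.

\begin{bigthm}\label{thmB}
Let $d\geq 5$ be odd and let $m\geq 2$. There are based maps
\[
S^{m(d-3)}\xrightarrow{\ \gamma_m\ } B\D(D^d)\xrightarrow{\ \kappa_m\ } QS^{m(d-3)}
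\]
whose composite represents $\pm 2m(m+1)(m+2)\in\pi_0^s$.
\end{bigthm}

Thus the diffeomorphism group of a single disc contains all the stable stems away from $6$.

\begin{bigcor}\label{corC}
Let $d\geq 5$ be odd and let $p\geq 5$ be prime. Then $\pi_{N-1}\D(D^d)\otimes\Z_{(p)}$ has a direct summand
\[
\bigoplus_m \pi^s_{N-m(d-3)}\otimes \Z_{(p)},
\]
where $m\geq 2$ runs over the integers with $N/2+1\leq m(d-3)\leq N$ and $p\nmid m(m+1)(m+2)$. For every $j>0$, the $p$-primary part of $\pi_j^s$ is a direct summand of $\pi_k\D(D^d)$ for infinitely many $k$.
\end{bigcor}

In the lowest dimension there is a small explicit bound.

\begin{bigcor}\label{corD}
$\pi_k\D(D^5)\neq 0$ for every $k\geq 13$.
\end{bigcor}

In even dimensions our method applies to the concordance group $\mathrm{C}(D^d)$, though not to $\D(D^d)$ itself (see Remark \ref{remeven}).

\begin{bigcor}\label{corE}
Theorems \ref{thmA} and \ref{thmB} and Corollaries \ref{corC} and \ref{corD} remain true when $\D(D^d)$ is replaced by $\mathrm{C}(D^{d-1})$. In particular $\pi_k\mathrm{C}(D^4)\neq 0$ for every $k\geq 13$.
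\end{bigcor}

\subsection{Strategy and organization}
As in \cite{BL,Wang}, we produce torsion by composing a geometric class with homotopy classes of spheres. Our geometric classes $\gamma_m$ are a version of Watanabe's. Configuration space integrals are real cohomology classes and cannot see such composites, so the main task is to construct $\kappa_m$.

A disc bundle carries a nowhere zero vertical vector field, and it is topologically trivial. It therefore gives a family of topological flows on $\R^d$ without short periodic orbits. We write down equations for maps from the vertices of a planar metric graph to $\R^d$. These equations mix the flow with translations. The absence of short periodic orbits makes the space of solutions compact. Planar metric graphs form a manifold built from the moduli space $M_{0,n}$, and the relevant bundles over it are trivial. The Pontryagin--Thom construction then gives $\kappa_m$.

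Several ideas here come from earlier work. Periodic orbits were counted by Fuller \cite{Ful}, and graphs of flow lines by Fukaya \cite{Fuk}. Our finite-dimensional reduction is in the spirit of Dold \cite{Dold}. The signed number of planar embeddings of a trivalent graph is a weight system studied by Bar-Natan \cite{BN}. The graphing construction in Section \ref{secvertex} is a standard source of string links, see \cite{Koy}. The locality argument which evaluates $\kappa_m$ on $\gamma_m$ follows Kuperberg and Thurston \cite{KT} and Watanabe \cite{Wat}.

In Section \ref{sec2} we construct $\kappa_m$ and state an integral formula for its degree. In Section \ref{sec3} we construct the bundles on which we evaluate it. The main results are proved in Section \ref{sec4}, and the integral formula in Section \ref{sec5}.

Throughout, we fix
\[
d=2\ell+1\geq 5,\qquad m\geq 2,\qquad n=m+2,\qquad a=m(d-3).
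\]
The standard basis of $\R^d$ is $\e_1,\dots,\e_d$.

\section{Flows, planar graphs and stable cohomotopy classes}\label{sec2}

\subsection{Vector fields and flows}\label{secflows}
A \emph{family} over a finite complex $B$ is a pair $(E,v)$. Here $E\to B$ is a bundle with fibre $\R^d$ and structure group $\mathrm{Diff}_c(\R^d)\simeq\D(D^d)$, and $v$ is a nowhere zero vertical vector field equal to $\e_1$ outside a compact set. Let $\mathcal B$ be the classifying space of families, based at $(\R^d,\e_1)$.

By the Alexander trick there is a topological trivialization $E\cong B\times\R^d$ which is the identity outside a compact set, and it is unique up to isotopy. We write $h\colon E\to\R^d$ for its second component.

\begin{lem}\label{lemsplit}
There is a based weak equivalence $\mathcal B\simeq B\D(D^d)\times\Omega^dS^{d-1}$ over $B\D(D^d)$. The base component of $\mathcal B$ is a loop space.
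\end{lem}

\begin{proof}
On the universal bundle choose $h$ and a vertical metric, both standard outside $D^d$ and on the base fibre. For a sufficiently small positive function $s$ on the base, the formula
\[
\xi\longmapsto h(\exp_x(s\xi))-h(x)\in\R^d\setminus 0
\]
gives a fibre homotopy trivialization of the vertical unit sphere bundle. It is standard outside a fixed ball. Passing to sections gives the first claim. The second follows from Morlet's theorem that $B\D(D^d)$ is a $d$-fold loop space \cite{BL}.
\end{proof}

In the coordinates $h$, the flow of $v$ is a continuous family $\varphi_s=\varphi^b_s$ of topological flows on $\R^d$, indexed by $b\in B$. For all small $\ep>0$ it has the following properties.
\begin{itemize}
\item[(F1)] For every $T$ there is an $R$ such that $\varphi_s(x)=x+s\e_1$ whenever $|s|\leq T$ and $|x|\geq R$.
\item[(F2)] $\varphi_s(x)\neq x$ whenever $0<|s|\leq n\ep$.
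\end{itemize}
The construction in Sections \ref{secequations} and \ref{secclass} uses only these two properties.

\subsection{Planar graphs}\label{secgraphs}
A \emph{planar graph} $\Gamma$ is a finite connected graph in the oriented $2$-sphere, with all valences at least $3$ and with $n$ faces. Three of the faces are marked as $F_1,F_2,F_3$. We allow loops and multiple edges, and we work up to orientation-preserving homeomorphism. The marking rules out nontrivial automorphisms.

Write $\Gamma^0$ and $\Gamma^1$ for the sets of vertices and edges. Then $|\Gamma^1|-|\Gamma^0|=m$. We have $|\Gamma^1|\leq 3m$, with equality exactly when $\Gamma$ is trivalent. A \emph{cycle} always means an embedded cycle.

Let $C_\Gamma\subset[0,\infty)^{\Gamma^1}$ be the set of edge lengths $t=(t_e)$ for which the edges of length zero form a forest. Gluing the spaces $C_\Gamma$ by collapsing these forests gives a space $\M$, with one open cell $(0,\infty)^{\Gamma^1}$ for each $\Gamma$. Let $\widetilde\M$ be its finite cover in which all $n$ faces are numbered. We use the genus zero case of the ribbon graph decomposition of moduli space, due to Strebel, Harer, Mumford and Thurston (see \cite{Harer,Loo}).

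\begin{thm}\label{thmribbon}
There is a $\Sigma_n$-equivariant homeomorphism $\widetilde\M\cong M_{0,n}\times(0,\infty)^n$. Its second component records the perimeters of the faces, and it takes mirror images to complex conjugates.
\end{thm}

A directed edge $e$ runs from $e_-$ to $e_+$. Its reverse is $\bar e$, and the faces on its left and right are $L(e)$ and $R(e)$. It is a bridge exactly when $L(e)=R(e)$. Let $\partial F$ be the sum of the directed edges with $L(e)=F$, and let $P$ be the space of real functions on the faces other than $F_1$. Evaluating cochains on the chains $\partial F$ gives an exact sequence
\begin{equation}\label{eqexact}
0\longrightarrow\R\longrightarrow C^0(\Gamma;\R)\xrightarrow{\ \delta\ }C^1(\Gamma;\R)\xrightarrow{\ \oint\ }P\longrightarrow 0.
\end{equation}
The spaces $P\cong H^1(\Gamma;\R)$ form a flat vector bundle over $\M$.

\begin{lem}\label{lemmoduli}
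\begin{itemize}
\item[(a)] The bundle $P$ is pulled back from an open set $\mathcal U\subset\C^{n-3}$, and $\M$ is the total space of $P\oplus\R$ over $\mathcal U$. The bundle $P\oplus P$ is trivial.
\item[(b)] There is an orientation of $T\M\oplus P$ with the following property. For trivalent $\Gamma$, the induced orientation of $\R^{\Gamma^1}\oplus H^1(\Gamma;\R)$ is unchanged if we alter the marking or pass to the mirror image.
\end{itemize}
\end{lem}

\begin{proof}
(a) Put the punctures corresponding to $F_1,F_2,F_3$ at $\infty,0,1$. Then $\mathcal U=M_{0,n}/\Sigma_{n-3}$ is the space of unordered configurations of $n-3$ points in $\C\setminus\{0,1\}$. This is an open set of monic polynomials. Logarithms of perimeters identify $\M$ with $P\oplus\R$. Evaluation of polynomials of degree less than $n-1$ at the finite punctures trivializes $P\otimes\C$.

(b) On $\widetilde\M$ use the complex orientation of $M_{0,n}$, and orient $(0,\infty)^n$ and $H^1(\Gamma;\R)\cong P$ by the numbering. A permutation of the faces changes each of the last two orientations by its sign. Taking the mirror image changes the first by $(-1)^{n-3}$. It reverses every $\partial F$, so it changes the third by $(-1)^{n-1}$.
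\end{proof}

We use this orientation for all signs. Namely, order the vertices of a trivalent graph, and order and direct its edges. This orients $C^0(\Gamma;\R^d)$ and $C^1(\Gamma;\R^d)$. It also orients $P$ by \eqref{eqexact}, and hence the cell of $\Gamma$. As $d$ is odd, the local degrees and integrals below do not depend on these choices.

\subsection{Two cochains}
For a function $g$ on the faces, with values in a Euclidean space, put
\[
\nabla g(e)=t_e\bigl(g(L(e))-g(R(e))\bigr).
\]
Then
\begin{equation}\label{eqenergy}
\sum_F\langle g(F),\nabla g(\partial F)\rangle=\sum_{e\in\Gamma^1}t_e\,|g(L(e))-g(R(e))|^2.
\end{equation}
For $t\in C_\Gamma$ the duals of the edges of positive length connect all the faces, so \eqref{eqenergy} vanishes only for constant $g$. Hence $\oint$ has a unique right inverse $\sigma\colon P\to C^1(\Gamma;\R)$ with values of the form $\nabla g$. It is smooth in $t\in C_\Gamma$ and compatible with collapses, and its values vanish on edges of length zero.

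The first cochain is $\omega=\sigma(\ep,\dots,\ep)$. It satisfies
\begin{equation}\label{eqomega}
|\omega(e)|\leq n\ep,\qquad \omega(\gamma)\in\{\pm\ep,\dots,\pm(n-1)\ep\}\quad\text{for every cycle }\gamma.
\end{equation}
For the first claim write $\omega=\nabla g$ and suppose $g(L(e))>g(R(e))$. The sum of $\omega(\partial F)$ over the faces with $g(F)\geq g(L(e))$ is at most $(n-1)\ep$. It is also a sum of nonnegative edge values, one of which is $\omega(e)$. For the second claim, count the faces which $\gamma$ separates from $F_1$.

Next choose a bounded function $z$ on the faces, with values in $\mathrm{span}(\e_2,\e_3)$ and depending continuously on the point of $\M$, such that
\[
|z(F)-z(F')|\geq 1\qquad\text{for }F\neq F'.
\]
To obtain it, start with the positions of the punctures in $\C$, with $\infty$ replaced by $1$ plus the sum of the moduli of the others. The unordered configuration space of $n$ points in $\C$ deforms into a compact subset. Apply such a deformation and rescale. By approximation we may take $z$ smooth on each $C_\Gamma$.

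Finally we direct the bridges. If a bridge lies in a face other than $F_1$, direct it away from the side containing $\partial F_1$. If it lies in $F_1$, direct it away from the side containing $\partial F_2$. This rule is compatible with collapses. Some cycle $\gamma_0$ in the boundary of $F_1$ separates $F_1$ from $F_2$, and \emph{every bridge points away from $\gamma_0$}. This is clear in the first case. In the second case it holds because the disc bounded by $\gamma_0$ and containing $F_2$ does not contain the bridge.

The second cochain $w\in C^1(\Gamma;\e_1^\perp)$ is given by $w(e)=t_e\e_4$ on the directed bridges, and by $w=\nabla z$ on all other edges.

\subsection{The equations}\label{secequations}
A \emph{system} $\Psi$ over $B$ assigns a map $\Psi_e\colon\R^d\to\R^d$ to each $b\in B$, each $t\in C_\Gamma$ and each directed edge $e$ of $\Gamma$. We require it to be jointly continuous and compatible with collapses, with $\Psi_e=\mathrm{id}$ when $t_e=0$. For $u\in C^0(\Gamma;\R^d)$ define $\mathcal F(u)\in C^1(\Gamma;\R^d)$ by
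\[
\mathcal F(u)(e)=\Psi_{\bar e}(u(e_+))-\Psi_e(u(e_-)).
\]
A \emph{solution} is a tuple $(b,\Gamma,t,u)$ with $\mathcal F(u)=0$. We call $\Psi$ \emph{proper} if, on the set of solutions, $(\Gamma,t)$ stays in a compact subset of $\M$ and $u$ is bounded.

The system we care about is
\begin{equation}\label{eqsystem}
\Psi^0_e(x)=\varphi_{\omega(e)/2}(x)+\tfrac12w(e).
\end{equation}
For any $u$ put
\[
x_e=\varphi_{\omega(e)/2}(u(e_-)),\qquad D_e=x_{\bar e}-x_e.
\]
The equations of $\Psi^0$ read $D_e=w(e)$. The next lemma shows that $\Psi^0$ is proper, and it leaves room for later deformations.

\begin{lem}\label{lemcompact}
Fix a constant $C$, a function $c(s)$ with $c(s)\to 0$ as $s\to 0$, and an increasing function $\mathcal R(s)$. Consider all $(b,\Gamma,t,u)$ such that every edge satisfies
\begin{itemize}
\item[(i)] $|D_e-w(e)|\leq C$;
\item[(ii)] $|D_e|\leq c(t_e)$;
\item[(iii)] $|\langle D_e,\e_1\rangle|\leq\ep/(4m)$ if $|x_e|,|x_{\bar e}|\geq \mathcal R(t_e)$.
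\end{itemize}
Then $t$ and $u$ are bounded, and there is a $t_0>0$ such that every cycle has an edge of length at least $t_0$. In particular $(\Gamma,t)$ stays in a compact subset of $\M$.
\end{lem}

\begin{proof}
Along an edge we have
\[
u(e_+)=\varphi_{\omega(e)/2}\bigl(\varphi_{\omega(e)/2}(u(e_-))+D_e\bigr).
\]
The maps $\varphi_s$ with $|s|\leq n\ep$ are uniformly equicontinuous by (F1). Let $x$ be the position of a vertex on a cycle $\gamma$. If the lengths of the edges of $\gamma$ tend to zero, then (ii) forces $|\varphi_{\omega(\gamma)}(x)-x|$ to tend to zero. But this quantity has a positive lower bound by (F1), (F2) and \eqref{eqomega}. This gives $t_0$.

By (i) we have $\delta u=w+O(1)$, so $w(\partial F)=\nabla z(\partial F)$ is bounded. By \eqref{eqenergy} and the choice of $z$, the edges which are not bridges have bounded length. Hence $\delta u$ is bounded on them.

Suppose a vertex of a cycle $\gamma$ is very far from the origin. Then so are all its vertices, and (F1) and (iii) give
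\[
|\langle\delta u(e),\e_1\rangle-\omega(e)|\leq\ep/(4m)
\]
on its edges. Summing over at most $3m$ edges gives $|\omega(\gamma)|\leq 3\ep/4$, contrary to \eqref{eqomega}. So $u$ is bounded on all cycles.

Now let $e$ be a bridge. There is a cycle beyond it, since all valences are at least $3$. An embedded path from $\gamma_0$ to that cycle crosses $e$, and it crosses each of its bridges in the chosen direction. Along this path $\langle u,\e_4\rangle$ increases by at least $t_e-O(1)$. Thus $t_e$ is bounded, and then so is $u$.
\end{proof}

\subsection{The stable cohomotopy class}\label{secclass}
If $B$ is a closed oriented $a$-manifold, the \emph{degree} of a stable map $B_+\to S^a$ is the image of $[B]$ in $H_a(S^a)=\Z$.

\begin{prop}\label{propclass}
A proper system $\Psi$ determines a stable homotopy class $\kappa(\Psi)\colon B_+\to S^a$, naturally in $B$. Suppose that $B$ is a closed oriented $a$-manifold and that there are finitely many solutions, all over open trivalent cells. Then, up to an overall sign, the degree of $\kappa(\Psi)$ is the sum of the local degrees of $(b,t,u)\mapsto\mathcal F(u)$ at the solutions.
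\end{prop}

\begin{proof}
The numbers of unknowns and equations jump when an edge collapses. We therefore rewrite the equations in a fixed vector space.

Let $\M'\subset\M$ be the open set where every cycle has an edge of length greater than $1$. Replacing each $t_e$ by $\max(t_e-1,0)$ defines a proper map $\M'\to\M$. From now on we work over $\M'$ and evaluate $\Psi$ and $\sigma$ at these shortened lengths. The solutions still lie over a compact set.

Cover this compact set by finitely many small open sets $O_\alpha\subset\M'$. On $O_\alpha$ we have a fixed graph $\Gamma_\alpha$ and a continuously varying collapse $\Gamma\to\Gamma_\alpha$ of a forest whose edges have length less than $1$. Choose a vertex $o_\alpha$ of $\Gamma_\alpha$. Choose nonnegative functions $p_\alpha,\chi_\alpha$ with compact support in $O_\alpha$, such that $\chi_\alpha=1$ on the support of $p_\alpha$ and $\sum p_\alpha=1$ on an open neighbourhood $O$ of the compact set.

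Put $H=\bigoplus_\alpha C^0(\Gamma_\alpha;\R^d)$. Given $b\in B$, $(\Gamma,t)\in O$, $\xi\in H$ and $y\in\R^d$, set
\[
u=y+\sum_\alpha p_\alpha\xi_\alpha\in C^0(\Gamma;\R^d),\qquad K=\delta u-\mathcal F(u).
\]
The cochain $K$ vanishes on the edges with $t_e\leq 1$. Write $K=\delta g+\sigma(\oint K)$. Then $g$ is constant along those edges, so over $O_\alpha$ it descends to $\Gamma_\alpha$. Normalize it by $\sum p_\alpha g(o_\alpha)=0$, and define
\[
\Phi(b,\Gamma,t,\xi,y)=\Bigl((\xi_\alpha-\chi_\alpha g)_\alpha,\ \oint K\Bigr)\in H\oplus P^{\oplus d}.
\]
This is continuous across the cells. Indeed, near any point the new edges are collapsed in all the relevant $\Gamma_\alpha$, and $K$ vanishes on them.

If $\Phi=0$, then $u=y+g$ and $K=\delta g$, so $\mathcal F(u)=0$. Conversely, a solution $u$ comes from exactly one zero of $\Phi$, namely $y=\sum p_\alpha u(o_\alpha)$ and $\xi_\alpha=\chi_\alpha(u-y)$. So $\Phi$ has a compact zero set.

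Now take the product of $\Phi$ with the identity of $P$. By Lemma \ref{lemmoduli}(a), the source becomes an open subset of $B\times\R^b$ with
\[
b=2(n-3)+2(n-1)+1+\dim H+d.
\]
The target becomes $H\oplus P^{\oplus(d+1)}$, which is trivial because $d+1$ is even. Its rank is $\dim H+(d+1)(n-1)=b+a$. A map from an open subset of $B\times\R^b$ to $\R^{b+a}$ with compact zero set has a Pontryagin--Thom collapse $B_+\wedge S^b\to S^{b+a}$. This is $\kappa(\Psi)$.

Adding a set $O_\alpha$ with $p_\alpha=\chi_\alpha=0$ only multiplies $\Phi$ by an identity map. For a fixed cover, two choices of functions are joined by first enlarging the $\chi_\alpha$ and then interpolating the $p_\alpha$. The normalization of $g$ can be interpolated too. So the class is independent of the choices, and it is natural in $B$.

Near a solution over an open trivalent cell, all the relevant $\Gamma_\alpha$ equal $\Gamma$. Then $g\mapsto(\chi_\alpha g)_\alpha$ is a right inverse of $\xi\mapsto\sum p_\alpha\xi_\alpha$. In the resulting splitting of $H$, the map $\Phi$ is the product of an identity map and
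\[
u\longmapsto \Bigl([u-g],\oint K\Bigr)\in \bigl(C^0(\Gamma;\R^d)/\R^d\bigr)\oplus P^{\oplus d}.
\]
Since $\mathcal F(u)=\delta(u-g)-\sigma(\oint K)$, the last assertion follows.
\end{proof}

Naturality over $B\times[0,1]$ shows that $\kappa(\Psi)$ is invariant under proper homotopies. For a family put $\kappa(E,v)=\kappa(\Psi^0)$. It is independent of $h$ and of the small number $\ep$. As $\mathcal B$ has the weak homotopy type of a countable complex, the Milnor sequence gives a based map
\[
\kappa\colon\mathcal B\longrightarrow QS^a
\]
which induces $\kappa(E,v)$ for every family over a finite complex.

\subsection{An integral formula}\label{secformula}
Let $(E,v)$ be a smooth family over a closed oriented $a$-manifold $B$. Write $E^{(k)}$ for the $k$-th fibre power of $E$. We make the following choices.

Choose a vertical metric which is standard outside a compact set. For small $\rho>0$, choose a Thom form $\tau$ on the vertical tangent bundle which is supported in $|\xi|\leq\rho$, is odd under $\xi\mapsto-\xi$, and depends only on $\xi$ outside a compact subset of $E$. Fix a smooth $\nu\colon(0,\infty)\to(0,1]$ with $\nu(s)=s$ near $0$ and $\nu(s)=1$ for $s\geq 1/4$. Transport $\tau$ along the open embedding
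\[
(x,\xi,s)\longmapsto\bigl(\exp_x(-\nu(s)\xi),\ \exp_x(\nu(s)\xi),\ s\bigr),\qquad|\xi|<2\rho,
\]
and extend by zero. This gives a closed $d$-form $\widetilde U$ on $E^{(2)}\times(0,\infty)$. For $s\geq 1/4$ it is pulled back from a Thom form $U$ of the diagonal in $E^{(2)}$. Let $U_0$ be the translation-invariant form on $\R^d\times\R^d$ which agrees with $U$ near infinity.

Choose a smooth map $q\colon E\to\R^d$ which is the identity outside a compact set. Choose a compactly supported form $\eta$ on $E^{(2)}$, odd under exchanging the two points, such that
\begin{equation}\label{eqeta}
d\eta=U-(q\times q)^*U_0.
\end{equation}
Fix a smooth $\lambda\colon\R\to[0,1]$ with $\lambda(s)=0$ for $s\leq 1/4$ and $\lambda(s)=1$ for $s\geq 3/4$. On $E^{(2)}\times(0,\infty)\times\e_1^\perp$ define
\[
A(x,y,s,w)=\bigl(q(x)+\tfrac12\lambda(s-1)w,\ q(y)-\tfrac12\lambda(s-1)w\bigr)
\]
and the closed $d$-form
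\begin{equation}\label{eqtheta}
\theta=\begin{cases}\widetilde U-d(\lambda(s)\eta),& s\leq 1,\\ A^*U_0,& s\geq 3/4.\end{cases}
\end{equation}
The two expressions agree on the overlap by \eqref{eqeta}. For an edge $e$ of a trivalent graph $\Gamma$, let $\theta_e$ be the pullback of $\theta$ to $(0,\infty)^{\Gamma^1}\times E^{(2m)}$ under
\[
(t,u)\longmapsto(x_e,x_{\bar e},t_e,w(e)).
\]

\begin{thm}\label{thmformula}
Fix $(E,v)$, $\ep$, $q$ and the metric. For all sufficiently small $\rho$, and all choices of $\tau$ and $\eta$,
\[
\deg\kappa(E,v)=\pm\sum_{\Gamma\ \mathrm{trivalent}}\ \int_{(0,\infty)^{\Gamma^1}\times E^{(2m)}}\ \bigwedge_{e\in\Gamma^1}\theta_e,
\]
and the integrals converge absolutely.
\end{thm}

We prove this in Section \ref{sec5}.

\section{Some clasper families}\label{sec3}

Put $r=\ell-1\geq 1$, so that $a=2mr$. Cohomology has real coefficients from now on.

\subsection{The bundle at a vertex}\label{secvertex}
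Remove small open balls around three interior points $y_1,y_2,y_3$ of $D^{\ell+1}$, and let $V$ be the product of $D^\ell$ with the result. Thus $V$ is $D^\ell\times D^{\ell+1}$ with three tubes $T_1,T_2,T_3$ removed. It is homotopy equivalent to a wedge of three $\ell$-spheres, the meridians $\mu_1,\mu_2,\mu_3$ of the tubes.

Let $Y=D^{\ell+1}\setminus\{y_1,y_2\}\simeq S^\ell\vee S^\ell$. Represent the Whitehead product in $\pi_{2\ell-1}(Y)$ by a smooth map
\[
f\colon S^r\times D^\ell\longrightarrow Y
\]
which equals $y_3$ near $(*\times D^\ell)\cup(S^r\times\partial D^\ell)$. We keep it well away from the first two balls and from $\partial D^{\ell+1}$.

Over $(s,x)\in S^r\times D^\ell$, move the centre of the third ball to $f(s,x)$. The complements of the balls form a bundle $\widetilde V\to S^r\times D^\ell$, trivialized near the boundary by translating the third ball. We regard $\widetilde V\to S^r$ as a $V$-bundle trivialized near $\partial V$.

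Choose a connection on $\widetilde V\to S^r\times D^\ell$ which is standard near the boundary and over $*\times D^\ell$. Let $v_1,v_2$ be the horizontal lifts of the first two coordinate fields $\partial_1,\partial_2$ of $D^\ell$. They are linearly independent and vertical over $S^r$, and near $\partial V$ they equal $\partial_1,\partial_2$.

Let $\overline V$ be the quotient of $\widetilde V$ by the projection $S^r\times\partial V\to\partial V$. Since $\dim\partial V<3\ell-1$, the fundamental class of $(\widetilde V,\partial\widetilde V)$ defines a class $[\overline V]\in H_{3\ell}(\overline V)$.

\begin{lem}\label{lemvertex}
\begin{itemize}
\item[(a)] After filling in any one tube, with the field $\partial_1$ on it, the pair $(\widetilde V,v_1)$ is concordant relative to the boundary to the constant family with field $\partial_1$.
\item[(b)] $H^*(\overline V)$ is concentrated in degrees $0,\ell,2\ell,3\ell$, and $H^\ell(\overline V)\cong H^\ell(V)$.
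\item[(c)] Let $c_1,c_2,c_3\in H^\ell(\overline V)$ be dual to the meridians. Then $\langle c_ic_jc_k,[\overline V]\rangle$ is $\pm1$ if $i,j,k$ are distinct, and $0$ otherwise.
\end{itemize}
\end{lem}

\begin{proof}
(a) Filling $T_3$ removes all dependence on $f$. After filling $T_1$ or $T_2$, the map $f$ becomes null-homotopic. In each case the bundle over $S^r\times D^\ell$ becomes trivial relative to the boundary. The space of connections is convex, so the field deforms to $\partial_1$.

(b) The quotient of $\overline V$ by the base fibre is $\Sigma^r(V/\partial V)$, and $H^*(V,\partial V)$ lies in degrees $\ell+1$ and $2\ell+1$.

(c) Suppose some index is missing from $i,j,k$, and fill the corresponding tube $T$. The three classes extend over $\overline V\cup T$. Let $\overline W$ be the analogue of $\overline V$ for the filled bundle. The natural map $\overline W\to\overline V\cup T$ takes $[\overline W]$ to $[\overline V]$. By (a), $\overline W$ retracts onto $V\cup T\simeq S^\ell\vee S^\ell$, and the retraction is an isomorphism on $H^\ell$. So the product vanishes.

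For the remaining product, consider the projection $\widetilde V\to Y$. On the boundary $S^r\times D^\ell\times S^\ell$ of the third tube it is linearly homotopic to $f$. Attach a collar there. Use it first for this homotopy and then as the cone coordinate in the reduced mapping cone of $f$. We obtain a map
\[
\overline V\longrightarrow Y\cup_fD^{2\ell}\simeq S^\ell\times S^\ell
\]
which pulls the two generators back to $c_1,c_2$. The preimage of an interior point of the top cell is a transversely cut out copy of $\mu_3$. Hence $\langle c_1c_2c_3,[\overline V]\rangle=\pm\langle c_3,\mu_3\rangle=\pm1$.
\end{proof}

\subsection{The family of a graph}
Let $G$ be a $3$-connected simple trivalent graph with $2m$ vertices which embeds in the sphere. For example, take the tetrahedron if $m=2$ and a prism if $m\geq 3$.

Embed $G$ in $\R^d$. Replace the middle of each edge by a Hopf link of two round $\ell$-spheres, one attached to each half of the edge. Each vertex $i$ now carries a tripod with three spheres. Let $V_i$ be a thin regular neighbourhood of it. We identify $V_i$ with $V$ so that the spheres are the meridians and the tubes are thickenings of their flat spanning discs.

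The $V_i$ are disjoint. Among the other handlebodies, the tube of $V_i$ belonging to an edge $ij$ meets only $V_j$. Meridians of different handlebodies have linking number $\pm1$ if they belong to the same edge of $G$, and $0$ otherwise.

Add collars to get $V_i\subset V_i'\subset V_i''$, with the $V_i''$ still disjoint. Since $S^{2\ell}$ is $\ell$-connected, we can deform $\e_1$ through nowhere zero fields, with compact support, until it equals $\partial_1$ on each $V_i''$.

Let $B=(S^r)^{2m}$, with coordinates $b_i$. In $B\times\R^d$ replace each $V_i$ by the fibre of $\widetilde V$ over $b_i$, with the field $v_1$. This gives a smooth family $(E,v)$ over the $a$-manifold $B$. For a set $I$ of vertices, let $E_I$ be its restriction to the subproduct $B_I=\prod_{i\in I}S^r$.

\begin{lem}\label{lemsphere}
The classifying map $B\to\mathcal B$ of $(E,v)$ factors up to homotopy through the collapse $B\to S^a$.
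\end{lem}

\begin{proof}
Let $I$ be a nonempty proper set of vertices. Choose $i\in I$ adjacent to a vertex outside $I$. The corresponding tube $T$ of $V_i$ misses all $V_j$ with $j\in I\setminus\{i\}$. Since $\pi_{\ell+1}S^{2\ell}=0$, we may deform $v$ over $B_I$ so that it equals $\partial_1$ on $T$, keeping it fixed on the $V_j$ with $j\in I$. By Lemma \ref{lemvertex}(a), the classifying map on $B_I$ then factors up to homotopy through $B_{I\setminus\{i\}}$. By induction it is null-homotopic.

The base component of $\mathcal B$ is a loop space. The suspension $\Sigma B$ splits as a wedge of spheres, compatibly with the subproducts. We have shown that the adjoint of the classifying map is null on all of these spheres except the top one, which proves the lemma.
\end{proof}

\subsection{Local forms}
For a point of $E^{(k)}$, let $I$ be the set of $i$ such that the interior of $V_i$ contains one of the $k$ points. Near this point there is a projection $E^{(k)}\to E_I^{(k)}$ which forgets the other parameters. Call a form \emph{local} if near every point it is pulled back along this projection.

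Let $\overline{E^{(k)}}$ be the quotient of $E^{(k)}$ in which these other parameters are forgotten. Local forms are the sections of a complex of fine sheaves on this locally compact space. Its stalks are stalks of de Rham complexes of manifolds, so it resolves the constant sheaf. Hence local forms with compact support compute $H_c^*(\overline{E^{(k)}})$. In the same way, a closed form on $\widetilde V$ which is pulled back from $V$ near the boundary defines a class on $\overline V$, and its integral is its value on $[\overline V]$. The same holds for products of copies of $\overline V$.

Choose the metric and $\tau$ separately on the bundles $\widetilde V_i$ and on the fixed complement, independently of the parameters on the collars. Then $U$ is local for small $\rho$. Choose $q$ to be zero on a ball containing all the $V_i''$ and their tubes, and independent of $b$ outside that ball.

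\begin{lem}\label{lemlocal}
The form $\eta$ in \eqref{eqeta} can be chosen local.
\end{lem}

\begin{proof}
The right side of \eqref{eqeta} is closed, local, compactly supported and odd. A primitive can be antisymmetrized, so it suffices to show that $H_c^d(\overline{E^{(2)}})=0$.

Filter $\overline{E^{(2)}}$ by the number of remembered parameters which differ from the base point. Write $V^\circ$ for the interior of $V$. The strata are copies of
\[
\R^{2d},\qquad \R^r\times O,\qquad\R^{2r}\times V^\circ\times V^\circ,
\]
where $O=(V^\circ\times\R^d)\cup(\R^d\times V^\circ)$. By Poincar\'e duality, $H_c^*(V^\circ)$ vanishes below degree $\ell+1$. So $H_c^*(V^\circ\times V^\circ)$ vanishes below degree $d+1$. By Mayer--Vietoris, $H^*_c(O)$ vanishes below degree $d$. As $r\geq 1$, every stratum has $H_c^d=0$.
\end{proof}

\section{Proof of Theorem \ref{thmA} and Theorem \ref{thmB}}\label{sec4}

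\subsection{Proof of Theorem \ref{thmB}}
We first show that the family of Section \ref{sec3} satisfies
\begin{equation}\label{eqdegree}
\deg\kappa(E,v)=\pm 2n(n-1)(n-2).
\end{equation}

Consider the fields $\cos\vartheta\, v_1+\sin\vartheta\, v_2$ on $V_i''$. Take $\ep$ so small that, for each of them, the orbit segment with times $|s|\leq n\ep$ through a point of $V_i'$ is injective and stays in the interior of $V_i''$. We also require the segment to miss $V_i$ if the point lies on $\partial V_i'$. Then take $\rho$ much smaller still, and apply Theorem \ref{thmformula} with a local $\eta$.

\subsubsection{One vertex in each handlebody}
Suppose no vertex of $\Gamma$ lies in $V_i'$. Then none of the points $x_e$ lies in $V_i$. So the integrand is locally pulled back along the projection which forgets $b_i$. It has top degree and $r\geq 1$, so it vanishes.

There are $2m$ vertices and $2m$ handlebodies. We are left with one term for each trivalent $\Gamma$ and each bijection $\Gamma^0\cong G^0$. In this term, vertex $i$ ranges over the bundle with fibre $V_i'$. Collapsing the boundary of this bundle gives a copy $\overline V_i$ of $\overline V$.

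On this region the pairs $(x_e,x_{\bar e})$ stay a definite distance from the diagonal. For a loop this follows from $|\omega(e)|\geq\ep$. As $\rho$ is small, $\widetilde U$ and $U$ contribute nothing. We also have $q=0$, so $d\eta=0$ there. The form $A^*U_0$ is pulled back from the $(d-1)$-dimensional space $\e_1^\perp$, so it vanishes too. Thus
\[
\theta_e=-d\lambda(t_e)\wedge\eta_e,
\]
where $\eta_e$ is the closed form obtained by pulling back $\eta$ under $(x_e,x_{\bar e})$.

For fixed $t$, the form $\eta_e$ defines a class in $H^{2\ell}(\prod_i\overline V_i)$, and this class is independent of $t$. The form $\bigwedge_ed\lambda(t_e)$ has top degree in $t$ and integral $\pm1$. So our term is
\begin{equation}\label{eqterm}
\pm\Bigl\langle\prod_e[\eta_e],\ \prod_i[\overline V_i]\Bigr\rangle.
\end{equation}

\subsubsection{The classes of the edges}
Let $e$ be a loop. Then $\eta_e$ is the pullback of $\eta$ under $x\mapsto(\varphi_s(x),\varphi_{-s}(x))$, with $s=\omega(e)/2$. Rotate $v_1$ through $v_2$ to $-v_1$. This deforms the map to its composite with the exchange of the two points. The deformation stays in the region where $\eta$ is closed, and the pulled back forms remain independent of $b_i$ near $\partial V_i'$. Since $\eta$ is odd, $[\eta_e]=-[\eta_e]$, so $[\eta_e]=0$.

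Now let $e$ join distinct vertices $i$ and $j$. Shrinking the flow times to zero shows that $[\eta_e]$ is the class of $\eta$ on $\overline V_i\times\overline V_j$. By Lemma \ref{lemvertex}(b), its K\"unneth components have bidegrees $(2\ell,0)$, $(\ell,\ell)$ and $(0,2\ell)$.

Take a path from $\partial V_j'$ to infinity which misses $V_i''$ and all the $V_k$. By \eqref{eqeta}, $\eta$ is closed on the product of $\overline V_i$ with this path. It vanishes at the far end. So the $(2\ell,0)$-component is zero, and likewise the $(0,2\ell)$-component.

The $(\ell,\ell)$-component is determined in the base fibre. There $d\eta=U$ on pairs of points in the ball where $q=0$. By Stokes' theorem, the integral of $\eta$ over a product of two meridians is their linking number, up to sign. Hence $[\eta_e]=0$ unless $ij$ is an edge of $G$. In that case $[\eta_e]=\pm c\otimes c'$, where $c$ and $c'$ are dual to the two meridians belonging to that edge.

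\subsubsection{The count}
By Lemma \ref{lemvertex}(c), the term \eqref{eqterm} vanishes unless the bijection extends to an isomorphism of graphs $\Gamma\cong G$. In that case it equals $\pm1$. Once $\Gamma$ is identified with $G$, the classes $[\eta_e]$ depend only on $G$. So the sign depends only on the orientation of $\R^{G^1}\oplus H^1(G;\R)$ induced by Lemma \ref{lemmoduli}(b).

Planar graphs in our sense have no automorphisms. The nonzero terms therefore correspond to embeddings of $G$ in the oriented sphere together with a marking of three faces. By Whitney's theorem on $3$-connected graphs there are exactly two embeddings, and they are mirror images. Each has $n(n-1)(n-2)$ markings. All the signs agree by Lemma \ref{lemmoduli}(b). This proves \eqref{eqdegree}.

\subsubsection{Removing the vector field}
By Lemma \ref{lemsphere} and \eqref{eqdegree}, there is a class $\widetilde\gamma\in\pi_a\mathcal B$ with
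\[
\kappa_*\widetilde\gamma=\pm2m(m+1)(m+2).
\]
Let $\gamma_m$ be its image in $\pi_aB\D(D^d)$. Let $\iota\colon B\D(D^d)\to\mathcal B$ be the based section given by Lemma \ref{lemsplit}, and put $\kappa_m=\kappa\circ\iota$.

The difference $\iota_*\gamma_m-\widetilde\gamma$ comes from $\pi_{a+d}S^{d-1}$. This group is finite, because $m\geq 2$ gives $a+d>2d-3$. So the homomorphism $\kappa_*\colon\pi_a\mathcal B\to\Z$ vanishes on the difference. \qed

\subsection{Proof of Theorem \ref{thmA}}
For $y\in\pi_N(S^{m(d-3)})$, Theorem \ref{thmB} gives
\begin{equation}\label{eqcompose}
(\kappa_m)_*(\gamma_m\circ y)=\pm2m(m+1)(m+2)\,\Sigma^\infty y\in\pi^s_{N-m(d-3)}.
\end{equation}
We use the following theorem of Toda (\cite{Toda59}, see also \cite[\S4.4]{Rav}). For an odd prime $p$ there are elements $\alpha_1\in\pi^s_{2p-3}$ and $\beta_1\in\pi^s_{2p(p-1)-2}$ of order $p$ such that $\beta_1^i\neq0$ and $\alpha_1\beta_1^i\neq 0$ for $1\leq i\leq p-1$.

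Put $N=k+1$. Let $p>2(d-3)$ be a prime with $p\equiv 1\pmod{d-3}$. Modulo $d-3$, the degrees of $\alpha_1$ and $\beta_1$ are $-1$ and $-2$. Choose $1\leq i_0\leq(d-3)/2$ and $j\in\{0,1\}$ with $N\equiv-2i_0-j\pmod{d-3}$. The four elements
\[
y_u=\alpha_1^j\beta_1^{\,i_0+u(d-3)/2},\qquad u=0,1,2,3,
\]
are nonzero, since the exponent of $\beta_1$ is at most $2(d-3)$.

Each $m_u=(N-|y_u|)/(d-3)$ is an integer, and
\[
m_u=m_0-u(p^2-p-1)\equiv m_0+u\pmod p.
\]
So for some $u$ the prime $p$ does not divide $m_u(m_u+1)(m_u+2)$.

We have $|y_u|+1\leq 4dp^2$. If $N\geq 8dp^2$, then $m_u\geq 2$, and $\pi_N(S^{m_u(d-3)})$ is stable by the Freudenthal theorem. By \eqref{eqcompose}, $\gamma_{m_u}\circ y_u$ then has order $p$ in $\pi_NB\D(D^d)=\pi_k\D(D^d)$.

This applies to every prime $p\equiv 1\pmod{d-3}$ with $2(d-3)<p\leq\sqrt{N/(8d)}$. The prime number theorem for arithmetic progressions completes the proof. \qed

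\subsection{Proof of Corollaries}

\subsubsection{Proof of Corollary \ref{corC}}
In the stated range the groups $\pi_N(S^{m(d-3)})$ are stable. The maps $\gamma_m$ send their sum to $\pi_NB\D(D^d)$, and the maps $\kappa_m$ send it back. For $m'>m$ the composite $\kappa_{m'}\gamma_m$ is null by connectivity. So the resulting endomorphism of the sum is triangular. Its diagonal entries are $p$-local units by \eqref{eqcompose}, which proves the first assertion. For the second, apply \eqref{eqcompose} to the $p$-primary part of $\pi^s_j$ for each large $m\equiv 1\pmod p$. \qed

\subsubsection{Proof of Corollary \ref{corD}}
We show that $\pi_NB\D(D^5)\neq0$ for $N\geq 14$. For even $N$ use $\gamma_{N/2}$.

For odd $N$ use the nonzero elements $\alpha_t\in\pi^s_{2(p-1)t-1}$ of order $p$, which come from $S^3$ \cite[Chapter XIII]{Toda62}. By \eqref{eqcompose}, it suffices to write $N=2m+2(p-1)t-1$ with $t\geq1$, $m\geq 2$ and $p\nmid 2m(m+1)(m+2)$. The following choices cover $15\leq N\leq 35$, with $t=1$.
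\[
\begin{array}{c|ccc}
N&15,17,19&21&23,25,\dots,35\\ \hline
p&7&5&11\\
m&2,3,4&7&2,3,\dots,8
\end{array}
\]
For $N\geq 35$ take $p=5$. The values $t=1,2,3,4$ give four integers $m\geq 2$ which are distinct modulo $5$, and only three residues are excluded. \qed

\subsubsection{Proof of Corollary \ref{corE}}
We may take concordances of $D^{d-1}$ to be products near the top. They then extend to diffeomorphisms of $\R\times\R^{d-1}$ which are supported in $[0,\infty)\times D^{d-1}$ and are products over $[1,\infty)$. The analogous group of homeomorphisms is contractible, by two applications of the Alexander trick. So the universal $\R^d$-bundle over $B\mathrm{C}(D^{d-1})$ has a topological trivialization $h$ of the same form.

The field $\e_1$ is well defined outside $[0,1]\times D^{d-1}$, and its flow there is translation in the coordinates $h$. The proof of Lemma \ref{lemsplit}, with a metric which is a product over $[1,\infty)$, gives a nowhere zero vertical field equal to $\e_1$ outside a fixed ball and on the base fibre. Over finite complexes its flow satisfies (F1) and (F2). Proposition \ref{propclass} therefore gives a map $B\mathrm{C}(D^{d-1})\to QS^a$.

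Restrict this map along $B\D(D^d)\to B\mathrm{C}(D^{d-1})$. On finite complexes the restriction is $\kappa$ composed with a based section of $\mathcal B\to B\D(D^d)$. The last step in the proof of Theorem \ref{thmB} applies to any such section. So Theorem \ref{thmB} holds for $\mathrm{C}(D^{d-1})$. The other three results were deduced from Theorem \ref{thmB} alone. \qed

\section{Proof of the integral formula}\label{sec5}

We keep the notation of Section \ref{secformula}. We first show that sums of integrals like those in Theorem \ref{thmformula} are invariant under deformation. We then identify one such sum with the degree, and deform it to the sum defined by $\theta$.

\subsection{Propagators}
Attach the vertical tangent bundle of $E$ to $E^{(2)}\times(0,\infty)$ as a boundary at $s=0$, using the chart
\[
(x,\xi,s)\longmapsto(\exp_x(-s\xi),\exp_x(s\xi),s).
\]
Call the resulting manifold $\mathcal D$. The form $\widetilde U$ extends smoothly to $\mathcal D$, with boundary value $\tau$. Suppose two smooth families of fibrewise self-maps of $E$ depend on $s$ and are the identity at $s=0$. Then their product extends smoothly to $\mathcal D$, and it acts on the boundary by fibrewise translations.

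A \emph{propagator} $\Theta$ assigns to each directed edge $e$ of each planar graph $\Gamma$ a closed $d$-form $\Theta_e$ on the subspace of $\mathcal D\times C_\Gamma$ where $s=t_e$. We require that
\begin{itemize}
\item[(1)] exchanging the two points takes $\Theta_{\bar e}$ to $-\Theta_e$;
\item[(2)] $\Theta_e$ is compatible with collapsing other edges;
\item[(3)] at $t_e=0$, the form $\Theta_e$ has fibrewise compact support and fibre integral $1$.
\end{itemize}

Let $X_\Gamma$ be the space of pairs $(t,u)\in C_\Gamma\times E^{(|\Gamma^0|)}$ together with a lift of $(u(e_-),u(e_+),t_e)$ to $\mathcal D$ for every edge. The two projections $\mathcal D\to E\times[0,\infty)$ are submersions, and the edges of length zero form a forest. Hence $X_\Gamma$ is a manifold with corners. Its interior is $(0,\infty)^{\Gamma^1}\times E^{(|\Gamma^0|)}$. Its face $t_e=0$ is a vector bundle over $X_{\Gamma/e}$, with fibre the tangent space at the merged vertex.

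Call $\Theta$ \emph{proper} if $\bigwedge_e\Theta_e$ has compact support on $X_\Gamma$ for every trivalent $\Gamma$. In that case put
\[
I(\Theta)=\sum_{\Gamma\ \mathrm{trivalent}}\int_{X_\Gamma}\bigwedge_e\Theta_e.
\]
For each propagator below, the support of $\Theta_e$ satisfies (i)--(iii) of Lemma \ref{lemcompact} in the coordinates $h$. On this support the two points are also at distance $O(t_e)$ as $t_e\to0$. By that lemma, these conditions imply properness.

\begin{lem}\label{lemstokes}
If $\Theta$ is a proper propagator for the family $E\times[0,1]\to B\times[0,1]$, then its two ends have the same value of $I$.
\end{lem}

\begin{proof}
Apply Stokes' theorem to the closed form $\bigwedge_e\Theta_e$ on each $X_\Gamma\times[0,1]$. By (2) and (3), the face $t_e=0$ contributes the corresponding integral over $X_{\Gamma/e}\times[0,1]$. The sequence \eqref{eqexact} is compatible with collapsing an edge. So, up to a universal sign, the contribution is oriented by the boundary orientation of the cell of $\Gamma$.

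The space $\M$ is a manifold, and $T\M\oplus P$ is oriented. Each cell of codimension one therefore occurs exactly twice, with opposite signs. These contributions cancel, leaving only the two ends.
\end{proof}

\subsection{A smooth system}
Choose a smooth fibrewise map $j\colon B\times\R^d\to E$. Choose a smooth fibrewise homotopy $\psi_s\colon E\to E$, with $\psi_s=\mathrm{id}$ for $s\leq1/4$ and $\psi_s=j\circ q$ for $s\geq 3/4$. We take both to be the identity outside a compact set. They exist by smoothing $h^{-1}$ and a linear homotopy in the coordinates $h$.

Define a system by $\Psi^1_e=J_e\circ\varphi_{\omega(e)/2}$, where
\[
J_e(x)=\begin{cases}\psi_{t_e}(x),& t_e\leq 1,\\ j\bigl(q(x)+\tfrac12\lambda(t_e-1)w(e)\bigr),& t_e\geq 3/4.\end{cases}
\]
It is smooth on each $C_\Gamma\times E$. In the coordinates $h$, the maps $J_e$ have three properties:
\begin{itemize}
\item $J_e(x)-x-\frac12w(e)$ is uniformly bounded;
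\item $J_e=\mathrm{id}$ for $t_e\leq 1/4$;
\item $J_e(x)-x$ is orthogonal to $\e_1$ when $t_e$ is bounded and $x$ is far out.
\end{itemize}
So the solutions along the linear homotopy from $\Psi^0$ to $\Psi^1$ satisfy (i)--(iii) of Lemma \ref{lemcompact}. Hence $\kappa(\Psi^1)=\kappa(E,v)$.

Next we put $\Psi^1$ in general position, by induction on the dimension of the cells of $\M$. Over the open cell of $\Gamma$, the expected dimension of the solution set is
\[
a+|\Gamma^1|+d(|\Gamma^0|-|\Gamma^1|)=|\Gamma^1|-3m.
\]
Suppose there are no solutions over the cells of lower dimension. Then the solutions over this cell form a compact set.

Near a point of the cell, a given directed edge $e$ persists and has length bounded below. We may compose $\Psi^1_e$ with the flow of a compactly supported vertical vector field, for a time given by a bump function supported near that point. We take the bump function smooth on each $C_{\Gamma'}$. This moves $\Psi^1_e$ in any chosen direction and leaves the other directed edges unchanged. Finitely many such perturbations suffice to apply Sard's theorem. A small generic one makes the equations transverse over this cell and preserves what was achieved over the earlier cells.

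We obtain a smooth system $\Psi^2$, properly homotopic to $\Psi^1$. Its solutions are finite in number, are transverse, and lie over open trivalent cells.

For $i=1,2$ put
\[
\Theta^i_e=(\Psi^i_e\times\Psi^i_{\bar e})^*\widetilde U.
\]
These are propagators. For small $\rho$, in particular $2\rho\leq\ep/(4m)$, their supports satisfy (i)--(iii) with constants independent of $\rho$. The same holds along the homotopy from $\Psi^1$ to $\Psi^2$. So $I(\Theta^1)=I(\Theta^2)$ by Lemma \ref{lemstokes}.

As $\rho\to0$, the support of $\bigwedge_e\Theta^2_e$ shrinks to the solutions of $\Psi^2$. Near each solution this form is the pullback of a Thom form of a product of diagonals. For small $\rho$ its integral there is the intersection sign. Since $h$ preserves orientations, this is the local degree in Proposition \ref{propclass}. Therefore
\begin{equation}\label{eqI}
\deg\kappa(E,v)=\pm I(\Theta^1).
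\end{equation}

\subsection{Proof of Theorem \ref{thmformula}}
From now on let $A$ also record the point of $B$. Like $\theta_e$, the form $\Theta^1_e$ is pulled back under $(x_e,x_{\bar e},t_e,w(e))$ from a closed form on $\mathcal D\times\e_1^\perp$, namely
\[
\theta'=\begin{cases}(\psi_s\times\psi_s)^*\widetilde U,& s\leq 1,\\ A^*(j\times j)^*U,& s\geq 3/4.\end{cases}
\]

The closed form $(j\times j)^*U-U_0$ on $B\times\R^{2d}$ has compact support. Since $H_c^d(B\times\R^{2d})=0$, it equals $d\zeta$ for a compactly supported $\zeta$. Consider
\[
\theta'-\theta-d(\lambda(s)A^*\zeta).
\]
This form vanishes for $s\leq 1/4$ and for $s\geq 3/4$. In between, it is independent of $w$ and has compact support in $E^{(2)}$. The space $E^{(2)}\times(0,1)$ is homeomorphic to $B\times\R^{2d+1}$, so the form has a compactly supported primitive $\zeta'$ there.

Thus $\theta'-\theta=d\beta$ with $\beta=\lambda(s)A^*\zeta+\zeta'$. After antisymmetrizing, $\beta$ is odd under $(x,y,w)\mapsto(y,x,-w)$, as $\theta$ and $\theta'$ are.

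On the support of $\beta$, the parameter $s$ is bounded away from zero. The vectors $x+\frac12\lambda(s-1)w$ and $y-\frac12\lambda(s-1)w$ are bounded there. Since $|w(e)|=O(t_e)$, the pullback of this support satisfies (i)--(iii), with (iii) holding vacuously for a suitable function $\mathcal R$. The supports arising from $\theta$ and $\theta'$ satisfy these conditions too.

Let $c$ be the coordinate on $[0,1]$. The closed form $\theta+d(c\beta)$ now defines a proper propagator over $B\times[0,1]$. Its ends are $(\theta_e)_e$ and $\Theta^1$. In particular the integrands in Theorem \ref{thmformula} extend to compactly supported smooth forms on the $X_\Gamma$, so the integrals converge absolutely. The formula follows from Lemma \ref{lemstokes} and \eqref{eqI}. \qed

\subsection{Further remarks}

\begin{rem}\label{remeven}
The parity of $d$ is essential to the argument. For even $d$ the orientation of $P$ drops out of the signs, and different numberings of the faces contribute with opposite signs. So we obtain no analogue of Theorem \ref{thmA} for the diffeomorphism groups of even-dimensional discs. The number $2m(m+1)(m+2)$ is always divisible by $6$, which is why Corollary \ref{corC} excludes the primes $2$ and $3$.
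\end{rem}

\begin{rem}
The count in Section \ref{sec4} suggests that, on rational homotopy groups, $\kappa_m$ is a multiple of the Kontsevich class associated with the planar weight system of \cite{BN}. We have neither proved nor used this identification.
\end{rem}

\end{document}
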